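\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Id}{\mathrm{Id}}
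\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The stochastic multiphase mean curvature flow]{The stochastic multiphase mean curvature flow: Global solution and multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiphase mean curvature flow with a fluctuating bulk energy in each phase is a model for grain growth under random forcing. With three or more phases it has junctions and no comparison principle. We construct global martingale $BV$ solutions in every dimension, for any number of phases and any initial partition of finite perimeter. The noise is white in time and smooth in space, with constant variance $a\in(0,1)$. The solutions are sharp interface limits of a stochastic phase-field system. We prove that the phase-field energies converge to the area of the limiting partition, so that all interfaces have multiplicity one. In the deterministic multiphase theory this convergence is a standard hypothesis; here it is forced by the noise. We also show that the expected area at time $t$ is at most $C(t^{-1/2}+B^{1/2})$ for all initial partitions, where $B$ measures the spatial variation of the noise.
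\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Interfaces driven by curvature and noise have been studied for several decades, nearly always with two phases. The flow can then be described by one scalar function and obeys a comparison principle. Both features are lost when three phases meet. Even without noise, the convergence of multiphase approximation schemes to $BV$ solutions past singularities is usually proved under the hypothesis that no interfacial area is lost in the limit.

This paper treats the following problem. The torus $\T$, $d\ge2$, is divided into $N\ge2$ phases with indicator functions $\chi=(\chi_1,\dots,\chi_N)$. Let $\Sigma_{ij}(t)$ be the interface between phases $i$ and $j$, let $\kappa_{ij}$ be its mean curvature, and let $V_{ij}$ be the speed at which phase $i$ advances into phase $j$. We look for solutions of
\begin{subequations}\label{eq:flow}
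\begin{alignat}{2}
&V_{ij}\,\dd t=\kappa_{ij}\,\dd t+\circ\,\dd\xi_i-\circ\,\dd\xi_j &\qquad&\text{on }\Sigma_{ij}(t),\label{eq:flow a}\\
&\text{the interfaces meet at angles of }120^\circ &&\text{at triple junctions},\label{eq:flow b}\\
&\chi(0)=\chi^0 &&\text{in }\T,
\end{alignat}
\end{subequations}
where
\begin{equation}\label{eq:xi}
\xi_i(t,x)=\sum_{l=1}^\infty g_l(x)W_{il}(t),\qquad \sum_{l=1}^\infty g_l(x)^2=a\in(0,1),
\end{equation}
and the $W_{il}$ are independent real Wiener processes. We know of no earlier existence result for \eqref{eq:flow} with $N\ge3$.

Our starting point is the method used by Goldys, Soenjaya and Tran \cite{GST} for the stochastic Landau--Lifshitz--Baryakhtar equation. They keep the effective field as a second unknown and apply It\^o's formula to the free energy, whose dissipation is a norm of that field. Higher derivatives are then recovered from the relation that defines the field. We follow the same steps for a phase-field approximation of \eqref{eq:flow} with interface width $\eps$. The obstacle is that the It\^o correction of the energy is of order $\eps^{-2}$ relative to the energy, so it cannot be treated by Gronwall's inequality. We choose the approximation so that this correction combines with part of the drift into a negative sum of squares (Proposition~\ref{pro:energy}). This gives bounds on the energy, the effective field and the full Hessian which are uniform in $\eps$.

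These bounds do not by themselves exclude several layers collapsing onto one interface. That is done by a second argument (Proposition~\ref{pro:mult}). Every layer contributes to the quadratic variation of the phase indicators, whether or not it is visible in the limit. The indicators stay in $[0,1]$, so their quadratic variation must be balanced by the diffusion term in their equation. That term only sees the visible interfaces, and hence there are no others.

The deterministic version of \eqref{eq:flow} goes back to Mullins' model of grain growth \cite{Mul}, and its formal derivation from a vector-valued Allen--Cahn equation is in \cite{BR}. Random forcing of phase boundaries was introduced in \cite{KO}. In \eqref{eq:flow a}, the field $-\dot\xi_i$ is a fluctuating bulk energy density of phase $i$. The three forcing terms around a triple junction add up to zero, which is the kinematic condition for a $120^\circ$ junction to persist.

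Without noise, global multiphase flows were constructed by Brakke \cite{Bra}, Kim and Tonegawa \cite{KT}, and Stuvard and Tonegawa \cite{ST}. The last of these also satisfy a $BV$ formulation, in terms of varifolds that may carry higher multiplicity. Laux and Otto \cite{LO} and Laux and Simon \cite{LS} proved that the thresholding scheme and the vector-valued Allen--Cahn equation converge to $BV$ solutions, assuming convergence of the time-integrated energies. This hypothesis originates in \cite{LSt}. Unconditional convergence for a class of potentials, as long as a strong solution exists, is proved in \cite{FM}.

The stochastic results known to us concern two phases. For spatially constant noise there are viscosity solutions \cite{LSo}, short-time classical solutions \cite{DLN}, and short-time Allen--Cahn limits with noise smoothed in time \cite{Fun,Web}. For transport noise, Yip \cite{Yip} and R\"oger and Weber \cite{RW} proved tightness of approximations. Xu and Zhou \cite{XZ} recently constructed the flow locally in time for space-dependent noise, and obtained it as a short-time sharp interface limit with noise smoothed in time. Graphs are treated in \cite{HRR,DHR,WZ}. That Stratonovich normal noise helps to control second derivatives was observed for graphs by Dabrock, Hofmanov\'a and R\"oger \cite{DHR}, and Proposition~\ref{pro:energy} is a diffuse multiphase counterpart of their estimate.

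For all $d\ge 2$ and $N\ge2$ we prove:
\begin{enumerate}[(i)]
\item compactness of the phase-field approximations and convergence of their energies, with no additional hypothesis (Theorem~\ref{the:limit});
\item existence of a global martingale $BV$ solution of \eqref{eq:flow} from any partition of finite perimeter (Theorem~\ref{the:exist});
\item a bound on the expected area that is independent of the initial partition (Theorem~\ref{the:coarse}).
\end{enumerate}
We do not prove uniqueness, and all surface tensions and mobilities are equal. The argument needs $a>0$, so it does not remove the energy hypothesis in the deterministic problem.

\section{Preliminaries}

\subsection{Notations}
Let $\T=\R^d/\mathbb Z^d$. Integrals without a domain are over $\T$, and functions are identified with their periodic extensions. The standard basis of $\R^N$ is $e_1,\dots,e_N$, and $\mathbf 1=(1,\dots,1)$.

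A \emph{partition} is a function $\chi\in BV(\T;\{e_1,\dots,e_N\})$. For $i\neq j$, the set $\Sigma_{ij}$ is the intersection of the reduced boundaries of $\{\chi_i=1\}$ and $\{\chi_j=1\}$, and $n_{ij}$ is its unit normal pointing into phase $i$. We put
\[
\Per(\chi)=\sum_{i<j}\Hd(\Sigma_{ij})=\frac12\sum_i|\nabla\chi_i|(\T).
\]

Fix a radial function $\varrho\in C_c^\infty(B_1)$ with $\int_{\R^d}\varrho^2=1$. Let $\eta=\varrho^2$, $\eta_\delta=\delta^{-d}\eta(\cdot/\delta)$, and $v^\delta=\eta_\delta*v$ for a function or measure $v$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:glaeser}
\delta|\nabla v^\delta|\le C(v^\delta)^{1/2}\le C\qquad\text{if }0\le v\le1 .
\end{equation}
Fix also $\sigma>d/2$, so that bounded sets of measures are relatively compact in $H^{-\sigma}(\T)$. Unless stated otherwise, constants $C$ and $c$ depend only on $d$, $N$ and $a$, while $C_T$ may also depend on $T$ and on the noise.

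\subsection{Assumptions}
We assume \eqref{eq:xi} and that $\sum_l\|g_l\|_{H^s}^2<\infty$ for every $s$. We set
\[
b(x)=\sum_l|\nabla g_l(x)|^2,\qquad B=\max_{\T}b .
\]
This covers every smooth translation invariant covariance with variance $a\in(0,1)$. It also covers spatially constant noise, for which $B=0$. We regard $W=(W_{il})$ as a continuous process in a Hilbert space $U_0$ into which $\ell^2$ has a Hilbert--Schmidt embedding.

\subsection{Formulations and main results}
A partition $\chi$ \emph{has mean curvature} $\kappa$ if $\kappa_{ij}=-\kappa_{ji}\in L^2(\Sigma_{ij})$ and
\begin{equation}\label{eq:curv}
\sum_{i<j}\int_{\Sigma_{ij}}(\Id-n_{ij}\otimes n_{ij}):\nabla X\,\dd\Hd
=\sum_{i<j}\int_{\Sigma_{ij}}\kappa_{ij}\,n_{ij}\cdot X\,\dd\Hd
\qquad\forall X\in C^1(\T;\R^d).
\end{equation}
This determines $\kappa$ uniquely. For a piecewise smooth partition it says that $\kappa_{ij}=\dv n_{ij}$ and that the conormals sum to zero at the junctions, which is \eqref{eq:flow b}.

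\begin{definition}\label{def:sol}
A \emph{martingale $BV$ solution} of \eqref{eq:flow} on $[0,T]$ consists of a filtered probability space satisfying the usual conditions, independent Wiener processes $W_{il}$ with respect to its filtration, and an adapted process $\chi$ with paths in $C([0,T];L^1(\T;\R^N))$, such that almost surely:
\begin{enumerate}
\item $\chi(t)$ is a partition for every $t$, and $\sup_{t\le T}\Per(\chi(t))<\infty$;
\item $\chi(t)$ has mean curvature $\kappa(t)$ for a.e.\ $t$, and $\int_0^T\sum_{i<j}\int_{\Sigma_{ij}}\kappa_{ij}^2\,\dd\Hd\dd t<\infty$;
\item for every $i$, every $\varphi\in C^\infty(\T)$ and every $t\in[0,T]$,
\begin{align}\label{eq:weak}
\int\varphi\chi_i(t)&=\int\varphi\chi_i^0+a\int_0^t\!\!\int\chi_i\Delta\varphi\,\dd s
+(1-a)\sum_{j\ne i}\int_0^t\!\!\int_{\Sigma_{ij}}\varphi\kappa_{ij}\,\dd\Hd\dd s\nonumber\\
&\quad+\sum_{j\ne i}\sum_l\int_0^t\Big(\int_{\Sigma_{ij}}\varphi g_l\,\dd\Hd\Big)(\dd W_{il}-\dd W_{jl}).
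\end{align}
\end{enumerate}
\end{definition}

\begin{remark}
For $a=0$, \eqref{eq:weak} is the motion law of the $BV$ formulation in \cite{LO,LS}. The following formal computation, which is not used in the proofs, shows that it is the It\^o form of \eqref{eq:flow a}.

Let $r$ be the signed distance to a smooth piece of $\Sigma_{ij}$, positive in phase $i$. On the interface, $\dd r=\kappa_{ij}\dd t+\dd\xi_i-\dd\xi_j$, with no correction because $\sum_lg_l\nabla g_l=0$. Hence $\dd\chi_i=\delta_0(r)\dd r+a\delta_0'(r)\dd t$, while $\Delta\chi_i=\delta_0'(r)+\kappa_{ij}\delta_0(r)$. This gives \eqref{eq:weak} away from the junctions; compare the It\^o form for graphs in \cite{DHR}.

If the two faces of a wedge of angle $\alpha$ are displaced by $s_1$ and $s_2$, the corner contributes the extra volume $(2s_1s_2+(s_1^2+s_2^2)\cos\alpha)/(2\sin\alpha)$ per unit measure of the edge. In \eqref{eq:flow} we have $\alpha=120^\circ$, $\langle s_1,s_2\rangle=at$ and $\langle s_1\rangle=\langle s_2\rangle=2at$. The junctions therefore add no It\^o term.
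\end{remark}

We next define the approximation. For $\eps\in(0,1)$ and a smooth map $z:\T\to\R^N$, write $z_{ij}=z_i-z_j$ and, for $i\neq j$,
\[
u_k=\frac{\exp(z_k/\eps)}{\sum_l\exp(z_l/\eps)},\qquad m_{ij}=\frac{u_iu_j}{\eps},\qquad P_{ij}=|\nabla z_{ij}|^2-1 .
\]
The energy is $\cE=\int\rho$, where
\begin{equation}\label{eq:rho}
\rho=\frac12\sum_{i<j}m_{ij}\big(|\nabla z_{ij}|^2+1\big)=\frac\eps2\sum_k\frac{|\nabla u_k|^2}{u_k}+\frac{1-|u|^2}{4\eps}.
\end{equation}
In terms of the unit vector $(\sqrt{u_k})_k$, this is an exchange energy with cubic anisotropy. The phase-field system is
\begin{subequations}\label{eq:pf}
\begin{align}
\dd z_k&=\big((1+a)H_k-a\Delta z_k\big)\dd t+\dd\xi_k,\qquad z(0)=z_0^\eps\in C^\infty(\T;\R^N),\\
H_k&=\Delta z_k+\frac1{2\eps}\sum_{l\ne k}u_lP_{kl}.\label{eq:H}
\end{align}
\end{subequations}
We call $H$ the effective field and write $H_{ij}=H_i-H_j$. It vanishes when $z$ is affine with all $|\nabla z_{ij}|=1$, which gives exact profiles for flat interfaces and junctions. Explicit junctions of this kind are familiar from supersymmetric sigma models \cite{Eto}. In the variable $u$, the noise is of the type used in stochastic replicator dynamics \cite{FH}. By Proposition~\ref{pro:smooth}, \eqref{eq:pf} has a unique global smooth solution.

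In the following theorems, $T>0$ is arbitrary and the deterministic initial data satisfy
\begin{equation}\label{eq:data}
\sup_\eps\cE(z_0^\eps)<\infty,\qquad u^\eps(0)\to\chi^0\ \text{ in }L^1\text{ as }\eps\to0 .
\end{equation}

\begin{theorem}\label{the:limit}
Every sequence $\eps\to0$ has a subsequence $\eps_n$ with the following property. There are copies $(z^n,W^n)$ of $(z^{\eps_n},W)$ on one probability space, and a pair $(\chi,W)$, such that almost surely $(u^n,W^n)\to(\chi,W)$ in $C([0,T];L^1\times U_0)$ and $\chi(t)$ is a partition for every $t$. Moreover,
\begin{equation}\label{eq:encon}
\lim_{n\to\infty}\E\int_0^T\big|\cE(z^n(t))-\Per(\chi(t))\big|\,\dd t=0,
\end{equation}
and $\int\varphi m_{ij}^n\to\int_{\Sigma_{ij}}\varphi\,\dd\Hd$ in $L^1(\Omega\times(0,T))$ for all $i\ne j$ and $\varphi\in C(\T)$.
\end{theorem}

\begin{theorem}\label{the:exist}
Every limit $(\chi,W)$ in Theorem~\ref{the:limit} is a martingale $BV$ solution of \eqref{eq:flow}. For every partition $\chi^0$ there is such a solution with
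\begin{equation}\label{eq:solbound}
\E\Big[\sup_{t\le T}\Per(\chi(t))+\int_0^T\sum_{i<j}\int_{\Sigma_{ij}}\kappa_{ij}^2\,\dd\Hd\dd t\Big]\le C_T\Per(\chi^0).
\end{equation}
\end{theorem}

\begin{theorem}\label{the:coarse}
There is a constant $C=C(d,N,a)$ such that every limit in Theorem~\ref{the:limit} satisfies
\[
\E\Per(\chi(t))\le C\big(t^{-1/2}+B^{1/2}\big),\qquad 0<t\le T .
\]
\end{theorem}

\begin{remark}
By parabolic scaling, the same bound holds for the area per unit volume on a torus of any size. Thus the grain size, measured as volume divided by expected area, grows at least like $\sqrt t$ until it reaches the length $B^{-1/2}$. No such bound holds without noise, since arbitrarily fine arrays of parallel slabs are stationary.
\end{remark}

\subsection{Auxiliary facts}
We use the following standard results. For (F1)--(F3) see \cite[Theorems 2.56, 2.83, 3.59 and 4.17]{AFP}, and for (F4) see \cite[Lemma 2.1]{DGT}.
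\begin{enumerate}[(F1)]
\item For a partition $\chi$, $\Hd$-a.e.\ point either has density one for some phase, or lies in exactly one $\Sigma_{ij}$ with $i<j$ and has density $\frac12$ for phases $i$ and $j$. Also $\nabla\chi_i=\sum_{j\ne i}n_{ij}\Hd\res\Sigma_{ij}$.
\item Let $c_\eta=\int_{\R^{d-1}}(\eta*\eta)(y,0)\,\dd y>0$ and $0\le\vartheta\in L^1(\Sigma_{ij})$. For $\Hd$-a.e.\ $x\in\Sigma_{ij}$, as $\delta\to0$,
\[
\delta\,(\eta_\delta*\eta_\delta*\nabla\chi_i)(x)\to c_\eta n_{ij}(x),\qquad
\delta\,\big(\eta_\delta*\eta_\delta*(\vartheta\Hd\res\Sigma_{ij})\big)(x)\to c_\eta\vartheta(x).
\]
\item If $\limsup_{r\to0}r^{1-d}\mu(B_r(x))<\infty$ for $\mu$-a.e.\ $x$, then $\mu\ll\Hd$.
\item Let $W^n$ and $W$ be cylindrical Wiener processes on one probability space, each with its own filtration, and let $G^n$ and $G$ be predictable for the respective filtrations. If $W^n\to W$ in $C([0,T];U_0)$ and $G^n\to G$ in $L^2(0,T;\ell^2)$, both in probability, then $\int_0^\cdot G^n\dd W^n\to\int_0^\cdot G\,\dd W$ in $L^2(0,T)$ in probability.
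\end{enumerate}

Let $v>0$ be a smooth function, $q=\nabla\log v$ and $I(v)=|\nabla v|^2/v$. Direct differentiation gives the pointwise identities
\begin{equation}\label{eq:fisher}
I'(v)[v\phi]=v\big(|q|^2\phi+2q\cdot\nabla\phi\big),\qquad I''(v)[v\phi,v\phi]=2v|\nabla\phi|^2,\qquad I'(v)[\Delta v]=\Delta I(v)-2v|\nabla q|^2 .
\end{equation}

For a smooth map $z$, we put $q_k=\nabla\log u_k$, $\cI=\sum_ku_k|q_k|^2$, and
\[
m_k=\sum_{j\ne k}m_{kj},\qquad m=\sum_{i<j}m_{ij},\qquad f_k=\sum_{j\ne k}m_{kj}H_{kj},\qquad
\sT=\rho\,\Id-\sum_{i<j}m_{ij}\nabla z_{ij}\otimes\nabla z_{ij}.
\]
We also use the symmetric $N\times N$ matrices
\[
\sA=\operatorname{diag}(u)-u\otimes u,\qquad \sG=(\nabla z_i\cdot\nabla z_j)_{i,j},\qquad \Gamma=\sG-\tfrac12\Id .
\]
The matrix $\sA$ is nonnegative, and $(\sA v)_k=\sum_ju_ku_j(v_k-v_j)$. In particular $\sA\mathbf 1=0$, $f=\eps^{-1}\sA H$ and $\nabla u_k=\sum_{j\neq k}m_{kj}\nabla z_{kj}$. Finally, let
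\begin{gather*}
\cD=\int\sum_{i<j}m_{ij}H_{ij}^2,\qquad
\cR=\int\sum_{i<j}m_{ij}|\nabla^2z_{ij}|^2+\eps^{-3}\int\tr\big((\sA\Gamma)^2\big),\\
\cK=\int\sum_{i<j}m_{ij}\big(H_{ij}^2+|\nabla^2z_{ij}|^2+\eps^{-2}P_{ij}^2\big).
\end{gather*}
Note that $\tr((\sA\Gamma)^2)=|\sA^{1/2}\Gamma\sA^{1/2}|^2\ge0$. From \eqref{eq:rho} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:elem}
m\le2\rho,\qquad\sum_k|\nabla u_k|\le2\rho,\qquad\sum_k\|f_k\|_{L^1}\le(8\cD\cE)^{1/2},\qquad
2\|\rho-m\|_{L^1}\le\int\sum_{i<j}m_{ij}|P_{ij}|\le\eps(2\cK\cE)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:alg}
For every smooth $z$ we have $\cE'(z)[\zeta]=-\int f\cdot\zeta$, and
\begin{gather}
\Delta u_k+\eps^{-2}u_k(u_k-|u|^2)=\sum_{j\ne k}m_{kj}(2H_{kj}-\Delta z_{kj}),\label{eq:lap}\\
f_k=\Delta u_k-\tfrac12u_k(|q_k|^2-\cI)+\tfrac12\eps^{-2}u_k(u_k-|u|^2),\label{eq:f}\\
\dv\sT=-\sum_{i<j}m_{ij}H_{ij}\nabla z_{ij},\qquad\tr\sT=(d-1)\rho-\frac12\sum_{i<j}m_{ij}P_{ij},\label{eq:stress}\\
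\cK\le C(\cD+\cR).\label{eq:K}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Phi(s)=\log\sum_k\exp(s_k)$, so that $u=\nabla\Phi(z/\eps)$ and $\sA=\nabla^2\Phi(z/\eps)$. For a symmetric matrix $S$, let $y_k^S=(e_k-u)\cdot S(e_k-u)$. Differentiating $\tr(\sA S)$ gives
\[
\sum_{i,j}\partial_{kij}\Phi(z/\eps)\,S_{ij}=(\sA y^S)_k .
\]
We have $y^{\sG}_k=\eps^2|q_k|^2$ and $(\sA y^{\Id})_k=-2u_k(u_k-|u|^2)$. Since $P_{kl}=(e_k-e_l)\cdot\Gamma(e_k-e_l)$, we also have $\sum_{l\ne k}u_lP_{kl}=y_k^\Gamma+\tr(\sA\Gamma)$. Therefore
\[
\sA H=\sA\Delta z+\tfrac1{2\eps}\sA y^\Gamma,\qquad\Delta u=\eps^{-1}\sA\Delta z+\eps^{-2}\sA y^{\sG},\qquad y^{\sG}=y^\Gamma+\tfrac12y^{\Id}.
\]
These identities give \eqref{eq:lap}. They also give $f=\Delta u-\frac12\eps^{-2}\sA(y^{\sG}+\frac12y^{\Id})$, which is \eqref{eq:f}. As $\rho=\frac1{2\eps}\tr\big(\sA(\sG+\frac12\Id)\big)$, the same expression is minus the variational derivative of $\cE$. The tensor $\sT$ is the energy--momentum tensor of $\rho$, so $\dv\sT=-\sum_kf_k\nabla z_k$. This gives the first formula in \eqref{eq:stress}, and the second is immediate.

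For \eqref{eq:K}, fix a point of $\T$. Let $X$ and $X'$ be independent random vectors which equal $e_k-u$ with probability $u_k$. They have mean zero and covariance $\sA$. The variable $(X-X')\cdot\Gamma(X-X')$ equals $P_{ij}$ when the two indices are $i\neq j$, and vanishes when they agree. Expanding its second moment, we find
\[
\sum_{i<j}u_iu_jP_{ij}^2=\sum_{i<j}u_iu_j(y_i^\Gamma-y_j^\Gamma)^2+2\big(\tr(\sA\Gamma)\big)^2+2\tr\big((\sA\Gamma)^2\big).
\]
By \eqref{eq:H}, $y_i^\Gamma-y_j^\Gamma=2\eps(H_{ij}-\Delta z_{ij})$. Moreover $(\tr(\sA\Gamma))^2\le N\tr((\sA\Gamma)^2)$. Dividing by $\eps^3$ and integrating proves \eqref{eq:K}.
\end{proof}

\section{Phase-Field Approximation}

Let $z$ be a smooth solution of \eqref{eq:pf}. The It\^o correction in the equation for $u_k$ is
\[
\tfrac a2\eps^{-2}(\sA y^{\Id})_k=-a\eps^{-2}u_k(u_k-|u|^2).
\]
Rewriting it by \eqref{eq:lap}, we obtain
\begin{equation}\label{eq:u}
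\dd u_k=\big(a\Delta u_k+(1-a)f_k\big)\dd t+\sum_{j\ne k}m_{kj}(\dd\xi_k-\dd\xi_j).
\end{equation}
This has the same form as \eqref{eq:weak}, and is the reason for the coefficients in \eqref{eq:pf}. The noise term equals $u_k\sum_{j,l}\phi_k^{jl}\,\dd W_{jl}$, where
\[
\phi_k^{jl}=\eps^{-1}(\delta_{kj}-u_j)g_l .
\]

System \eqref{eq:pf} is quadratic in the gradient, so global regularity needs a proof. We adapt the classical gradient estimate for harmonic maps into a convex ball; see for instance \cite{Choi}.

\begin{proposition}\label{pro:smooth}
For each $\eps$, system \eqref{eq:pf} has a unique solution with paths in $C([0,\infty);C^s(\T))$ for every $s$. It is adapted and is a measurable function of $W$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\eps$ and on the noise. For each path of $\xi$, the function $z-\xi$ solves a semilinear heat equation. Its nonlinearity is smooth in $(z,\nabla z)$ and bounded by $C(1+\max_{i,j}|\nabla z_{ij}|^2)$. Picard iteration in $C^1$ and parabolic smoothing give a unique adapted smooth solution up to a stopping time $\tau^*$, at which the $C^1$ norm blows up if $\tau^*<\infty$. For $r>d$, the norm of $e^{t\Delta}:L^r\to C^1$ is integrable near $t=0$. It is therefore enough to bound the $L^{2r}$ norms of $\nabla z_{ij}=\eps(q_i-q_j)$ on $[0,\tau^*\wedge T)$.

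Let $\theta=(1-a)/2\in(0,\frac12)$. By \eqref{eq:f}, the drift in \eqref{eq:u} is
\[
\Delta u_k-\theta u_k(|q_k|^2-\cI)+\theta\eps^{-2}u_k(u_k-|u|^2).
\]
We apply It\^o's formula to $\cI$ at each point, using \eqref{eq:fisher} and $|\nabla u_j|^2\le\cI$. The last term above and the It\^o correction contribute at most $C(1+\cI)$ to the drift, and the noise coefficient of $\cI$ has $\ell^2$ norm at most $C(1+\cI)$. Since $\sum_ku_kq_k=0$, the first two terms contribute
\begin{align*}
&\Delta\cI-\sum_ku_k\big(2|\nabla q_k|^2+4\theta\,q_k\cdot(\nabla q_k)q_k+\theta|q_k|^4\big)+\theta\cI^2\\
&\qquad=\Delta\cI-\sum_ku_k\big(2(1-2\theta)|\nabla q_k|^2+4\theta|M_k|^2\big)+\theta\cI^2,
\qquad M_k:=\nabla q_k+\tfrac12q_k\otimes q_k .
\end{align*}
Now $\nabla\cI=2\sum_ku_kM_kq_k$, so $|\nabla\cI|^2\le4\cI\sum_ku_k|M_k|^2$. The drift of $\cI$ is thus at most
\[
\Delta\cI-\theta\frac{|\nabla\cI|^2}{1+\cI}+\theta\cI^2+C(1+\cI).
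\]

Put $\lambda=\theta(1-\theta)\cI$, $J=(1+\cI)^{1-\theta}$ and $v_k=u_k^{1-\theta}$. Then
\[
\text{drift of }J\le\Delta J+\lambda J+CJ,\qquad\text{drift of }v_k\ge\Delta v_k+\lambda v_k-Cv_k,
\]
and the noise coefficients are bounded by $CJ$ and $Cv_k$. The sum $v=\sum_kv_k$ takes values in $[1,N]$. For $n\ge2N$, consider
\[
\Psi=J^{n+1}\big(v-\tfrac12\big)^{-n}+\sum_kv_k^{-n}.
\]
This is a convex function of $(J,v_1,\dots,v_N)$, increasing in $J$ and decreasing in each $v_k$. The terms containing $\lambda$ give a nonpositive contribution to its drift, because
\[
n+1-\frac{nv}{v-\frac12}\le1-\frac n{2N}\le0 .
\]
Hence the drift of $\Psi$ is at most $\Delta\Psi+C_n\Psi$. So $e^{-C_nt}\int\Psi$ is a nonnegative local supermartingale on $[0,\tau^*)$, and it is almost surely bounded by the maximal inequality. Since $|q_k|^2\le\cI/u_k\le\cI^2+u_k^{-2}$, a large $n$ gives the required bound.
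\end{proof}

We now apply It\^o's formula to the energy, as in \cite{GST}.

\begin{proposition}\label{pro:energy}
The solution of \eqref{eq:pf} satisfies
\begin{equation}\label{eq:energy}
\dd\cE+\big((1-a)\cD+a\cR\big)\dd t=\Big(\int bm\Big)\dd t+\dd M,\qquad
\dd M=-\sum_{k,l}\Big(\int g_lf_k\Big)\dd W_{kl},
\end{equation}
and $\dd\langle M\rangle\le8a\cD\cE\,\dd t$.
\end{proposition}

\begin{proof}
We regard $\cE$ as a function of $u$, through the second expression in \eqref{eq:rho}, and use \eqref{eq:u}. A variation $\zeta$ of $z$ corresponds to the variation $\eps^{-1}\sA\zeta$ of $u$. By Lemma~\ref{lem:alg}, the term $(1-a)f$ therefore contributes $-(1-a)\int f\cdot H=-(1-a)\cD$, and the martingale part is $M$. By Minkowski's inequality and \eqref{eq:elem},
\[
\dd\langle M\rangle\le a\sum_k\|f_k\|_{L^1}^2\dd t\le8a\cD\cE\,\dd t .
\]

By \eqref{eq:fisher}, the term $a\Delta u$ contributes
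\[
a\int\Big(-\eps\sum_ku_k|\nabla q_k|^2+\frac1{2\eps}|\nabla u|^2\Big).
\]
Again by \eqref{eq:fisher}, the It\^o correction is
\[
\int\sum_{j,l,k}\Big(\frac\eps2u_k|\nabla\phi_k^{jl}|^2-\frac1{4\eps}(u_k\phi_k^{jl})^2\Big)
=\int\Big(\frac{b\tr\sA}{2\eps}+\frac a{2\eps}|\nabla u|^2-\frac a{4\eps^3}\tr(\sA^2)\Big),
\]
where the cross term vanishes because $\sum_ku_k(\delta_{kj}-u_j)=0$. The first term on the right is $\int bm$. Next,
\[
\nabla q_k=\eps^{-1}\Big(\nabla^2z_k-\sum_ju_j\nabla^2z_j\Big)-\eps^{-2}\sum_{i,j}\sA_{ij}\nabla z_i\otimes\nabla z_j .
\]
The first part has mean zero with respect to the weights $u_k$, and the second does not depend on $k$. Hence
\[
\eps\sum_ku_k|\nabla q_k|^2=\sum_{i<j}m_{ij}|\nabla^2z_{ij}|^2+\eps^{-3}\tr(\sA\sG\sA\sG).
\]
Also $|\nabla u|^2=\eps^{-2}\tr(\sA\sG\sA)$. The remaining terms thus add up to
\[
-a\int\sum_{i<j}m_{ij}|\nabla^2z_{ij}|^2-\frac a{\eps^3}\int\Big(\tr(\sA\sG\sA\sG)-\tr(\sA\sG\sA)+\frac14\tr(\sA^2)\Big).
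\]
The last integrand is $\tr((\sA\Gamma)^2)$, so this equals $-a\cR$.
\end{proof}

\begin{proposition}\label{pro:moments}
Let $p=1+\frac{1-a}{4a}>1$ and $\cE_0=\cE(z_0^\eps)$. Uniformly in $\eps$,
\begin{equation}\label{eq:moments}
\sup_{t\le T}\E[\cE(t)^p]\le C_T\cE_0^p,\qquad\E\Big[\sup_{t\le T}\cE(t)+\int_0^T\cK\,\dd t\Big]\le C_T\cE_0 .
\end{equation}
Moreover, $y(t)=\E\,\cE(t)$ satisfies, for $0\le s\le t$,
\begin{equation}\label{eq:y}
y(t)\le e^{2B(t-s)}y(s),\qquad\E\int_s^t\cK\,\dd r\le Ce^{2B(t-s)}y(s).
\end{equation}
\end{proposition}

\begin{proof}
We have $\int bm\le2B\cE$. By Proposition~\ref{pro:energy}, the drift of $\cE^p$ is at most
\[
2pB\cE^p+p\big(4a(p-1)-(1-a)\big)\cE^{p-1}\cD=2pB\cE^p .
\]
So $e^{-2pBt}\cE^p$ is a nonnegative supermartingale. This gives the first bound in \eqref{eq:moments} and
\[
\PP\Big(\sup_{t\le T}\cE>R\Big)\le C_T(\cE_0/R)^p .
\]
Since $p>1$, it follows that $\E\sup_{t\le T}\cE\le C_T\cE_0$. Localising \eqref{eq:energy} shows that $\E\int_0^T\cD\,\dd t<\infty$. Then $\E\langle M\rangle_T^{1/2}<\infty$, and $M$ is a martingale. The other estimates follow by taking expectations in \eqref{eq:energy} and using Gronwall's inequality and \eqref{eq:K}.
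\end{proof}

The next estimate compares the quadratic variation of $u_k$ with its gradient. For nonnegative measures $\mu_{ij}=\mu_{ji}$, write $\mu_k=\sum_{j\ne k}\mu_{kj}$ and
\[
Q_k^\delta(\mu)=(\mu_k^\delta)^2+\sum_{j\ne k}(\mu_{kj}^\delta)^2 .
\]
We write $Q_k^\delta(m)$ when $\mu_{ij}=m_{ij}\,\dd x$.

\begin{proposition}\label{pro:qv}
Let $F\in C^2([0,1])$ satisfy $F(0)=F'(0)=0$ and $0\le F''\le1$. If $B\delta^2\le a/4$ and $0\le s\le t$, then
\begin{equation}\label{eq:qv}
\Big(\frac a2-B\delta^2\Big)\E\int_s^t\!\!\int F''(u_k^\delta)\,Q_k^\delta(m)
\le a\,\E\int_s^t\!\!\int F''(u_k^\delta)|\nabla u_k^\delta|^2+1+\E\int_s^t(8\cD\cE)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
If $|x'-x''|\le2\delta$, then
\[
\sum_lg_l(x')g_l(x'')=a-\frac12\sum_l|g_l(x')-g_l(x'')|^2\ge a-2B\delta^2 .
\]
Hence $\sum_l((g_lh)^\delta)^2\ge(a-2B\delta^2)(h^\delta)^2$ for every function $h\ge0$. By \eqref{eq:u}, the quadratic variation of $u_k^\delta(x)$ has density
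\[
\sum_l\big((g_lm_k)^\delta\big)^2+\sum_{j\ne k}\sum_l\big((g_lm_{kj})^\delta\big)^2\ge(a-2B\delta^2)Q_k^\delta(m).
\]
We apply It\^o's formula to $\int F(u_k^\delta)$ and integrate the term $aF'(u_k^\delta)\Delta u_k^\delta$ by parts. The stochastic integral has an integrand bounded by $C\cE$ in $\ell^2$, so it is a martingale by \eqref{eq:moments}. Since $0\le F\le1$ and $0\le F'\le1$, the claim follows from \eqref{eq:elem}.
\end{proof}

\section{Proof of Theorem~\ref{the:limit}: Convergence of the Energies}

We begin with two deterministic lemmas. For a smooth map $z$, let
\[
X_\eps(z)=\big(u,(m_{ij})_{i<j},(m_{ij}H_{ij})_{i<j}\big)\in\mathcal X:=L^1(\T;\R^N)\times(H^{-\sigma})^{N(N-1)} .
\]
Let $\mathcal C_{\Lambda,\eps_0}$ be the closure in $\mathcal X$ of $\{X_\eps(z):\eps\le\eps_0,\ \cE+\cK\le\Lambda\}$. It is compact by \eqref{eq:elem}. Put $\mathcal C_\Lambda=\bigcap_{\eps_0>0}\mathcal C_{\Lambda,\eps_0}$.

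Each element $(\chi,(\mu_{ij}),(\zeta_{ij}))$ of $\mathcal C_\Lambda$ is the limit of a sequence $X_\eps(z)$ with $\eps\to0$ and $\cE+\cK\le\Lambda$. Along this sequence $m_{ij}\to\mu_{ij}$ and $m_{ij}H_{ij}\to\zeta_{ij}$ weakly as measures. By \eqref{eq:elem}, also $\rho\to\bar\mu:=\sum_{i<j}\mu_{ij}$. We omit the index of the sequence.

The first lemma uses Allard's monotonicity argument \cite{All} in diffuse form, as in \cite{Ilm,RS}.

\begin{lemma}\label{lem:density}
Let $(\chi,\mu,\zeta)\in\mathcal C_\Lambda$. Then $\chi$ is a partition, $|\nabla\chi_k|\le\mu_k$, and for $\bar\mu$-a.e.\ $x$,
\begin{equation}\label{eq:density}
0<\liminf_{r\to0}r^{1-d}\bar\mu(B_r(x))\le\limsup_{r\to0}r^{1-d}\bar\mu(B_r(x))<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\eps m=\frac12(1-|u|^2)$. Since $u$ takes values in the simplex and $\int w\le2\eps\Lambda$, the limit $\chi$ takes values in its vertices. Moreover $|\nabla u_k|\le m_k+\sum_{j\neq k}m_{kj}|P_{kj}|$, so \eqref{eq:elem} gives $|\nabla\chi_k|\le\mu_k$. To prove \eqref{eq:density}, fix $\gamma\in(0,\frac18)$.

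\emph{Step 1: the tails carry little mass.} Let $v=1-u_k$. By \eqref{eq:lap},
\[
\Delta v=\eps^{-2}u_k(u_k-|u|^2)-\beta_k,\qquad\|\beta_k\|_{L^1}\le C\Lambda .
\]
If $v\le\frac14$, then $u_k(u_k-|u|^2)\ge u_kv(1-2v)\ge v/3$. Also
\[
\eps|\nabla v|^2\le\eps m_k\sum_{j\neq k}m_{kj}|\nabla z_{kj}|^2\le2v\rho .
\]
We test the equation with $\eps\psi(v)$, where $\psi=1$ on $[0,\gamma]$, $\psi(v)=\log(4v)/\log(4\gamma)$ on $[\gamma,\frac14]$, and $\psi=0$ on $[\frac14,1]$. This gives
\[
\frac13\int_{\{v\le\gamma\}}\frac v\eps\le\frac{2\Lambda}{|\log4\gamma|}+C\eps\Lambda .
\]
Since $w\le1-\max_ku_k\le2w$, we conclude that $\int_{\{w\le\gamma/2\}}m\le C\Lambda(|\log4\gamma|^{-1}+\eps)$.

\emph{Step 2: a lower bound at scale $\eps$.} Tile $\T$ by equal cubes with side in $[\eps,2\eps]$. Call a cube $Q$ sparse if $\int_Qw\le\gamma^2|Q|/8$. In a sparse cube, $(w-\gamma/4)_+$ is nonzero on a set of measure at most $\gamma|Q|/2$. By the Sobolev--Poincar\'e and H\"older inequalities, and since $|\nabla w|\le2\rho$,
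\[
\int_{Q\cap\{w>\gamma/2\}}m\le\frac2\eps\int_Q(w-\gamma/4)_+\le C\gamma^{1/d}\int_Q\rho .
\]
Together with Step 1, this shows that the integral of $m$ over the sparse cubes is at most $C\Lambda(|\log4\gamma|^{-1}+\gamma^{1/d}+\eps)$. If $x$ lies in no sparse cube, then
\[
\int_{B_{r_0}(x)}\rho\ge c\gamma^2\eps^{d-1},\qquad r_0:=2\sqrt d\,\eps .
\]

\emph{Step 3: monotonicity.} Let $\omega=\sum_{i<j}m_{ij}(|H_{ij}||\nabla z_{ij}|+\eps^{-1}|P_{ij}|)$, so that $\int\omega\le C\Lambda$. Let $G_\eps$ be the set of points $x$ which lie in no sparse cube and satisfy
\[
\int_{B_r(x)}\omega\le\gamma^{-1}\int_{B_r(x)}\rho\qquad\text{for all }r\le\tfrac14 .
\]
By Step 2 and the maximal inequality for the measure $\rho\,\dd x$, which follows from Besicovitch's covering theorem,
\[
\limsup_{\eps\to0}\int_{\T\setminus G_\eps}m\le C\Lambda\big(|\log4\gamma|^{-1}+\gamma^{1/d}+\gamma\big)=:o(\gamma).
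\]
Here $o(\gamma)\to0$ as $\gamma\to0$.

Fix $x\in G_\eps$ and put $h(r)=\int_{B_r(x)}\rho$. We apply the divergence theorem on $B_r(x)$ to the field $x'\mapsto\sT(x')(x'-x)$. Using $\sT\le\rho\,\Id$ and \eqref{eq:stress}, we get
\[
rh'(r)\ge(d-1)h(r)-(\eps+r)\int_{B_r(x)}\omega\ge(d-1)h(r)-\frac{2r}\gamma h(r),\qquad\eps\le r\le\tfrac14 .
\]
Thus $e^{2r/\gamma}r^{1-d}h(r)$ is nondecreasing on this interval. By Step 2,
\[
c_\gamma r^{d-1}\le h(r)\le C_\gamma\Lambda r^{d-1},\qquad r_0\le r\le\tfrac14 .
\]

\emph{Step 4: passage to the limit.} Let $G$ be the closed set of all subsequential limits of points of $G_\eps$. The last display gives \eqref{eq:density} at every point of $G$. A compact set disjoint from $G$ has an open neighbourhood that misses $G_\eps$ for all small $\eps$ in the sequence. Hence $\bar\mu(\T\setminus G)\le o(\gamma)$. Letting $\gamma\to0$ finishes the proof.
\end{proof}

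The second lemma is the usual passage from convergence of the area to convergence of the curvature; compare \cite{LSt,LS}.

\begin{lemma}\label{lem:curv}
Let $(\chi,\mu,\zeta)\in\mathcal C_\Lambda$, and suppose that $\mu_{ij}=\Hd\res\Sigma_{ij}$ for all $i\neq j$. Then $\chi$ has mean curvature $\kappa$, and $\zeta_{ij}=\kappa_{ij}\mu_{ij}$.
\end{lemma}

\begin{proof}
Along a subsequence, $m_{ij}\nabla z_{ij}\to\nu_{ij}$ weakly, and $|\nu_{ij}|\le\mu_{ij}$ by \eqref{eq:elem}. We have $\sum_{j\neq i}\nu_{ij}=\nabla\chi_i$, and the measures $\mu_{ij}$, $j\neq i$, are mutually singular. So (F1) gives $\nu_{ij}=n_{ij}\mu_{ij}$. Expanding the square and using \eqref{eq:elem}, we find for every continuous vector field $X$ that
\begin{equation}\label{eq:normal}
\int m_{ij}|\nabla z_{ij}-X|^2\to\int|n_{ij}-X|^2\,\dd\mu_{ij}.
\end{equation}
The right-hand side can be made arbitrarily small by the choice of $X$.

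Since $\int m_{ij}H_{ij}^2\le\Lambda$, we have $\zeta_{ij}=\kappa_{ij}\mu_{ij}$ for some $\kappa_{ij}\in L^2(\mu_{ij})$. By \eqref{eq:normal} and the Cauchy--Schwarz inequality,
\[
m_{ij}\nabla z_{ij}\otimes\nabla z_{ij}\to n_{ij}\otimes n_{ij}\,\mu_{ij},\qquad m_{ij}H_{ij}\nabla z_{ij}\to\kappa_{ij}n_{ij}\,\mu_{ij}
\]
weakly as measures. Passing to the limit in the first identity of \eqref{eq:stress} gives \eqref{eq:curv}.
\end{proof}

We return to the stochastic problem and assume \eqref{eq:data}.

\begin{lemma}\label{lem:tight}
The laws of $u^\eps$ are tight on $C([0,T];L^1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:elem} and \eqref{eq:moments}, $u^\eps$ is bounded in probability in $L^\infty(0,T;BV)$. The drift in \eqref{eq:u} is bounded in probability in $L^2(0,T;H^{-\sigma-2})$, because
\[
\int_0^T\|f_k\|_{L^1}^2\,\dd t\le8\sup_{t\le T}\cE\int_0^T\cD\,\dd t .
\]
The noise coefficient has Hilbert--Schmidt norm at most $C_T\cE$ in $H^{-\sigma}$. We stop when $\cE$ exceeds a given level, and use the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion. This shows that $u^\eps$ is bounded in probability in $C^{1/4}([0,T];H^{-\sigma-2})$. Sets bounded in both spaces are relatively compact in $C([0,T];L^1)$; see \cite{Sim}.
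\end{proof}

By Skorokhod's theorem, there are a subsequence $\eps_n$ and copies $(u^n,W^n)$ that converge almost surely to some $(\chi,W)$ in $C([0,T];L^1\times U_0)$. By Proposition~\ref{pro:smooth}, $u^n$ comes from the solution $z^n$ of \eqref{eq:pf} driven by $W^n$. Almost surely, $\liminf_n\sup_t\cE(z^n(t))$ is finite by Fatou's lemma. So $\chi(t)$ is a partition for every $t$, and by \eqref{eq:elem},
\begin{equation}\label{eq:lsc}
\Per(\chi(t))\le\liminf_{n\to\infty}\cE(z^n(t)).
\end{equation}

We regard $X^n=X_{\eps_n}(z^n(t))$ as a random variable on $\Omega\times(0,T)$, with the probability measure $\PP\otimes\dd t/T$. By \eqref{eq:moments}, the event $\{\cE+\cK>\Lambda\}$ has probability at most $C'/\Lambda$, where $C'$ does not depend on $n$ or $\Lambda$. Hence the laws of $X^n$ are tight on $\mathcal X$. By the portmanteau theorem, every limit law is concentrated on $\bigcup_{\Lambda\in\mathbb N}\mathcal C_\Lambda$.

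\begin{proposition}[Multiplicity one]\label{pro:mult}
Let $\mathcal P$ be a limit law of $X^n$. For $\mathcal P$-a.e.\ $(\chi,\mu,\zeta)$, we have $\mu_{ij}=\Hd\res\Sigma_{ij}$ for all $i\ne j$.
\end{proposition}

\begin{proof}
By \eqref{eq:lsc} and \eqref{eq:moments}, $\Per(\chi)$ is $\mathcal P$-integrable. Take \eqref{eq:qv} on $[0,T]$ with $\delta$ fixed, and let $n\to\infty$. The spatial integral on the left is a nonnegative continuous function of $X^n$. The one on the right is a bounded continuous function of $u_k^n$, by \eqref{eq:glaeser}. The last two terms are bounded independently of $n$ and $\delta$. We multiply the resulting inequality by $\delta$ and let $\delta\to0$ along a sequence. Fatou's lemma gives
\begin{equation}\label{eq:key}
\int\liminf_{\delta\to0}\Big(\delta\int F''(\chi_k^\delta)\,Q_k^\delta(\mu)\Big)\dd\mathcal P
\le2\limsup_{\delta\to0}\int\Big(\delta\int F''(\chi_k^\delta)|\nabla\chi_k^\delta|^2\Big)\dd\mathcal P .
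\end{equation}
We use this with two choices of $F$.

\emph{Step 1: there are no hidden layers.} Let $\gamma\in(0,1)$, and choose $F$ with $F''=1$ on $[0,\gamma/2]$ and $F''=0$ on $[\gamma,1]$. By \eqref{eq:glaeser},
\[
\delta\int F''(\chi_k^\delta)|\nabla\chi_k^\delta|^2\le C\gamma^{1/2}\int|\nabla\chi_k^\delta|\le C\gamma^{1/2}\Per(\chi).
\]
Let $Z_k$ be the set of points at which phase $k$ has Lebesgue density zero. If $x\in Z_k$, then $F''(\chi_k^\delta)=1$ on $B_\delta(x)$ for all small $\delta$. Moreover,
\[
\delta\int F''(\chi_k^\delta)(\mu_k^\delta)^2=\int\delta\,\eta_\delta*\big(F''(\chi_k^\delta)\mu_k^\delta\big)\,\dd\mu_k ,
\]
and $\eta*\eta$ is positive near the origin. By Fatou's lemma, the integrand on the left of \eqref{eq:key} is therefore at least
\[
c\int_{Z_k}\liminf_{r\to0}r^{1-d}\mu_k(B_r(x))\,\dd\mu_k(x).
\]
This quantity does not depend on $\gamma$. Letting $\gamma\to0$, we see that it vanishes $\mathcal P$-almost surely.

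The lower density in the last integral is positive $\mu_k$-a.e., by \eqref{eq:density} and Besicovitch's differentiation theorem. Hence $\mu_k(Z_k)=0$ for every $k$, and so $\mu_{ij}(Z_i\cup Z_j)=0$. By \eqref{eq:density} and (F3), $\mu_{ij}\ll\Hd$. By (F1), the complement of $Z_i\cup Z_j$ agrees with $\Sigma_{ij}$ up to an $\Hd$-null set. Thus
\[
\mu_{ij}=\vartheta_{ij}\Hd\res\Sigma_{ij}
\]
for some $\vartheta_{ij}\in L^1(\Sigma_{ij})$. The inequality $|\nabla\chi_i|\le\mu_i$ gives $\vartheta_{ij}\ge1$.

\emph{Step 2: the visible layers are simple.} Now take $F''\equiv1$. We have $Q_k^\delta(\mu)\ge2\sum_{j\ne k}(\mu_{kj}^\delta)^2$. By (F2) and Fatou's lemma,
\[
\liminf_{\delta\to0}\delta\int Q_k^\delta(\mu)\ge2\sum_{j\ne k}\liminf_{\delta\to0}\int\delta\,(\eta_\delta*\eta_\delta*\mu_{kj})\,\dd\mu_{kj}
\ge2c_\eta\sum_{j\ne k}\int_{\Sigma_{kj}}\vartheta_{kj}^2\,\dd\Hd .
\]
On the other hand, $\delta|\eta_\delta*\eta_\delta*\nabla\chi_k|\le C$. By (F2) and dominated convergence,
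\[
\delta\int|\nabla\chi_k^\delta|^2=\sum_{j\ne k}\int_{\Sigma_{kj}}\delta\,(\eta_\delta*\eta_\delta*\nabla\chi_k)\cdot n_{kj}\,\dd\Hd\to c_\eta\sum_{j\ne k}\Hd(\Sigma_{kj}),
\]
and the left-hand side is at most $C\Per(\chi)$. So \eqref{eq:key} becomes
\[
\int\Big(\sum_{j\ne k}\int_{\Sigma_{kj}}(\vartheta_{kj}^2-1)\,\dd\Hd\Big)\dd\mathcal P\le0 .
\]
Since $\vartheta_{kj}\ge1$, we conclude that $\vartheta_{kj}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:limit}]
Let $\mathcal G$ be the set of points of $\bigcup_{\Lambda\in\mathbb N}\mathcal C_\Lambda$ at which $\mu_{ij}=\Hd\res\Sigma_{ij}$ for all $i\neq j$. We have
\begin{equation}\label{eq:borel}
2\,\Hd\res\Sigma_{ij}=|\nabla\chi_i|+|\nabla\chi_j|-|\nabla(\chi_i+\chi_j)|,
\end{equation}
and total variations are lower semicontinuous. So this measure is a Borel function of $\chi$, and $\mathcal G$ is a Borel set. By Lemma~\ref{lem:curv}, a point of $\mathcal G$ is determined by its first component. Hence $\mathcal G=\{\Theta(\chi)\}$ for a Borel map $\Theta$, defined on a Borel set of partitions. By Proposition~\ref{pro:mult}, every limit law of $X^n$ is concentrated on $\mathcal G$.

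The first component of $X^n$ converges almost everywhere to $\chi(t)$. In particular, $\Theta(\chi(t))$ is defined almost everywhere. The pairs $(X^n,\Theta(\chi(t)))$ are tight. Under any of their limit laws, both entries lie in $\mathcal G$ and have the same first component, so they are equal. Hence $X^n\to\Theta(\chi(t))$ in measure. That is, $\chi(t)$ has mean curvature $\kappa(t)$ almost everywhere, and
\begin{equation}\label{eq:conv}
m_{ij}^n\to\Hd\res\Sigma_{ij},\qquad m_{ij}^nH_{ij}^n\to\kappa_{ij}\Hd\res\Sigma_{ij}\qquad\text{in }H^{-\sigma},\text{ in measure on }\Omega\times(0,T).
\end{equation}

By \eqref{eq:moments}, the energies are bounded in $L^p(\Omega\times(0,T))$ with $p>1$, so they are uniformly integrable. By \eqref{eq:elem}, $\E\int_0^T\|\rho^n-m^n\|_{L^1}\dd t\to0$. The first part of \eqref{eq:conv} therefore gives \eqref{eq:encon}. It also gives the last assertion of the theorem for smooth $\varphi$, and then for continuous $\varphi$ by approximation.
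\end{proof}

\section{Proof of Theorem~\ref{the:exist}: Existence of a Martingale Solution}

\begin{proof}[Proof of Theorem~\ref{the:exist}]
Take the usual augmentation of the filtration generated by $(\chi,W)$. The increments of $W^n$ after time $s$ are independent of $(u^n,W^n)|_{[0,s]}$, and this property passes to the limit. So the $W_{il}$ are independent Wiener processes for this filtration.

The functional $(\mu,\zeta)\mapsto\int|\dd\zeta/\dd\mu|^2\dd\mu$ is lower semicontinuous under weak convergence of measures \cite[Example 2.36]{AFP}. By \eqref{eq:lsc}, \eqref{eq:conv}, Fatou's lemma and \eqref{eq:moments}, the left-hand side of \eqref{eq:solbound} is at most $C_T\limsup_\eps\cE(z_0^\eps)$. This proves (1) and (2) in Definition~\ref{def:sol}.

To prove \eqref{eq:weak}, we test \eqref{eq:u} with $\varphi$. The terms that are linear in $u^n$ converge almost surely, uniformly in $t$. By \eqref{eq:elem}, \eqref{eq:moments} and H\"older's inequality, $\int\varphi f_i^n$ is bounded in $L^{2p/(p+1)}(\Omega\times(0,T))$. This exponent exceeds one, so \eqref{eq:conv} gives
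\[
\int\varphi f_i^n\to\sum_{j\ne i}\int_{\Sigma_{ij}}\varphi\kappa_{ij}\,\dd\Hd\qquad\text{in }L^1(\Omega\times(0,T)).
\]

For each $l$, the coefficient $\int\varphi g_lm_{ij}^n$ converges in measure to $\int_{\Sigma_{ij}}\varphi g_l\,\dd\Hd$. The limit is predictable by \eqref{eq:borel}. The coefficient is bounded by $2\|\varphi\|_\infty\|g_l\|_\infty\sup_t\cE(z^n(t))$, this supremum is bounded in probability, and $\sum_l\|g_l\|_\infty^2<\infty$. So the coefficients converge in $L^2(0,T;\ell^2)$ in probability, and (F4) applies. This proves \eqref{eq:weak} for a.e.\ $t$. Both sides are continuous in $t$, so it holds for all $t$. A countable dense set of test functions gives a common null set.

It remains to construct initial data for a given partition $\chi^0$. Let $G(x)=c\exp(-\sqrt{1+|x|^2})$ have unit integral on $\R^d$, and let $G_\eps=\eps^{-d}G(\cdot/\eps)$. Set
\[
u=(1-\eps^2)\,G_\eps*\chi^0+\frac{\eps^2}N\mathbf 1,\qquad(z_0^\eps)_k=\eps\log u_k .
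\]
Since $|\nabla G|\le G$, we have $\eps|\nabla u_k|\le u_k$. Hence
\[
\eps\int\sum_k\frac{|\nabla u_k|^2}{u_k}\le\int\sum_k|\nabla u_k|\le2\Per(\chi^0).
\]
Moreover, $1-|u|^2\le2|u-\chi^0|$ and $\|u-\chi^0\|_{L^1}\le C\eps\Per(\chi^0)+2\eps^2$. So \eqref{eq:data} holds with $\limsup_\eps\cE(z_0^\eps)\le C\Per(\chi^0)$, and \eqref{eq:solbound} follows.
\end{proof}

\section{Proof of Theorem~\ref{the:coarse}: A Bound Independent of the Initial Partition}

\begin{proof}[Proof of Theorem~\ref{the:coarse}]
Let $\tau_0=a/(4B)$, with $\tau_0=\infty$ if $B=0$, and let $y(t)=\E\,\cE(z^\eps(t))$. Consider an interval $[s,t]$ of length $\tau\le\tau_0$. By \eqref{eq:y},
\[
\tfrac12y(t)\le y(r)\le2y(s)\quad\text{for }r\in[s,t],\qquad\E\int_s^t\cK\,\dd r\le Cy(s).
\]
We use \eqref{eq:qv} with $F''\equiv1$ and $\delta=\sqrt\tau$. Jensen's inequality gives $\int Q_k^\delta(m)\ge(\int m_k)^2$, and \eqref{eq:glaeser} gives $|\nabla u_k^\delta|^2\le C/\tau$. Summing over $k$, we obtain
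\[
\E\int_s^t\Big(\int m\Big)^2\dd r\le C+C\Big(\E\int_s^t\cD\,\dd r\Big)^{1/2}\Big(\int_s^ty\,\dd r\Big)^{1/2}\le C\big(1+\sqrt\tau\,y(s)\big).
\]
By \eqref{eq:rho} and Young's inequality, $\cE\le2\int m+\eps^2\cK$. Therefore
\[
\frac\tau2y(t)\le\int_s^ty\,\dd r\le C\sqrt\tau\big(1+\sqrt\tau\,y(s)\big)^{1/2}+C\eps^2y(s).
\]
By Young's inequality again, there are constants $C_0$ and $C_1$, depending only on $d$, $N$ and $a$, such that
\begin{equation}\label{eq:iter}
\sqrt{2\tau}\,y(t)\le C_1+\tfrac12\sqrt\tau\,y(s)\qquad\text{whenever }C_0\eps^2\le\tau\le\tau_0 .
\end{equation}

Fix $t\in(0,T]$, and put $\tau_*=\min(t,\tau_0)$ and
\[
t_j=t-\tau_*+2^{-j}\tau_*,\qquad Y_j=(2^{-j}\tau_*)^{1/2}y(t_j).
\]
For small $\eps$, let $j_*$ be the largest integer with $2^{-j_*}\tau_*\ge C_0\eps^2$. Applying \eqref{eq:iter} on $[t_{j+1},t_j]$ gives $Y_j\le C_1+\frac12Y_{j+1}$ for $0\le j<j_*$. Hence
\[
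Y_0\le2C_1+Y_{j_*}\le2C_1+(2C_0)^{1/2}\,\eps\sup_{r\le T}y(r).
\]
The last term tends to zero with $\eps$, by \eqref{eq:moments} and \eqref{eq:data}. By \eqref{eq:lsc} and Fatou's lemma,
\[
\E\Per(\chi(t))\le2C_1\tau_*^{-1/2}\le C\big(t^{-1/2}+B^{1/2}\big).\qedhere
\]
\end{proof}

\end{document}
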